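\documentclass[pre,onecolumn]{revtex4}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\REL}{\mathrm{REL}}
\newcommand{\THB}{\mathrm{TH}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Graph neural networks can do better than greedy algorithms:\\ Optimal approximation ratios for maximum independent set}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine how well message-passing networks, with depth independent of the system size, can approximate the maximum independent set (MIS) on arbitrary graphs of large degree. Schuetz, Brubaker and Katzgraber [arXiv:2302.03602] gave numerical evidence that such networks can match a greedy algorithm on random regular graphs, and argued that they could surpass it elsewhere. We construct a network of depth $O(\ln^3\Delta)$ that is within a factor $(1/2+o(1))\Delta/\ln\Delta$ of the optimum on every vertex-weighted graph of maximum degree $\Delta$. The ratio of the greedy algorithm is linear in $\Delta$. Furthermore, for unweighted graphs of average degree $d$, with arbitrary hubs, we obtain the ratio $(1/8+o(1))\,d/\sqrt{\ln d}$. Both ratios are optimal, including their leading constants. The first result also closes the gap in Alon's bounds on constant-time approximation of the independence number. We conclude with the limitations of these results and their relation to earlier methods.
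\end{abstract}

\maketitle

\textbf{Problem instances and guarantees.}
Angelini and Ricci-Tersenghi \cite{angelini} observed that the minimum-degree greedy algorithm finds larger independent sets on random regular graphs than the physics-inspired graph neural network (PI-GNN) of Ref.~\cite{schuetz}. In their reply \cite{reply}, Schuetz, Brubaker and Katzgraber closed the numerical gap for degree $3$ by changing the architecture and the penalty. They also argued that greedy algorithms are not a universal baseline, and that regular graphs miss the hubs of real networks. For large degree, random regular graphs cannot separate the two approaches to leading order, because greedy algorithms already reach the limit of all local algorithms there \cite{rahman,gamarnik}. We therefore compare them on \emph{all} graphs.

Let $G=(V,E)$ have $n$ vertices with values $c_v\ge0$. We write $N(v)$ and $N[v]$ for the open and closed neighborhoods, and $c(S)=\sum_{v\in S}c_v$, with the same convention for other vectors. Let $\OPT$ be the largest value of an independent set. In the unweighted case $c\equiv1$ it is the independence number $\alpha$.

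A \emph{network of depth $r$} is a message-passing GNN with random node features \cite{sato19,sato21}. Each vertex starts with $c_v$ and an independent uniform feature in $[0,1]$, which supplies its random bits and an almost surely unique name. In each of $r$ layers it replaces its state by a measurable function of that state and of the multiset of its neighbors' states. It then decides whether to join the output $I$, which must be independent almost surely. The layer maps may depend on a degree parameter. Equivalently, a network is a randomized $r$-round local algorithm. Its \emph{ratio} on a class of graphs is the supremum of $\OPT/\E\,c(I)$.

The greedy algorithm has ratio $(\Delta+2)/3$ on unweighted graphs of maximum degree $\Delta$ \cite{greed}. A standard example shows that no tie-breaking rule avoids linear growth. Join one vertex to an independent set of size $k\ge3$, and join that set completely to a $k$-clique. Greedy returns two vertices, while $\alpha=k$, $\Delta=2k-1$, and the average degree is at most $3k/2$.

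For local algorithms, Boppana, Halld\'orsson and Rawitz \cite{bhr} obtained in one round the ratios $(\Delta+1)/2$ without weights, about $0.529\Delta$ with weights, and $(d+2)/1.657$ for average degree $d$. They proved a lower bound $\Omega(\Delta/\log\Delta)$ and left open what further rounds can achieve. For the related task of estimating $\alpha$ in constant time, Alon \cite{alon} placed the best ratio between $\Omega(\Delta/\log\Delta)$ and $O(\Delta\log\log\Delta/\log\Delta)$. These are the best published bounds known to us. We prove the following.

\medskip
\textbf{Theorem 1.} \textit{For every $\eps\in(0,1)$ and all $\Delta\ge\Delta_0(\eps)$ there is a network of depth $O(\eps^{-5}\ln^3\Delta)$ such that, on every graph of maximum degree at most $\Delta$ and for all $c\ge0$,}
\begin{equation}
\E\,c(I)\ge(1-\eps)\,\frac{2\ln\Delta}{\Delta}\,\OPT .
\end{equation}

\textbf{Theorem 2.} \textit{For every $\eps\in(0,1)$ and all $d\ge d_0(\eps)$ there is a network of depth $O(\eps^{-5}\ln^3d)$ such that, on every unweighted graph of average degree at most $d$,}
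\begin{equation}
\E|I|\ge(1-\eps)\,\frac nd\Big(1+2\sqrt{\ln d}\;\frac{\alpha}{n}\Big)^{2}\ge(1-\eps)\,\frac{8\sqrt{\ln d}}{d}\,\alpha .
\label{eq:thm2}
\end{equation}

The second inequality in Eq.~(\ref{eq:thm2}) is $(1+y)^2\ge4y$. Neither theorem assumes anything about short cycles or cliques.

\medskip
\textbf{Hardest benchmark instances.}
Both theorems are sharp. We use the following result of Rahman and Vir\'ag \cite[Theorem 2.1]{rahman}: for every $\eps>0$ and all $k\ge k_0(\eps)$, every factor-of-i.i.d.\ independent set on the infinite $k$-regular tree has density at most $(1+\eps)\ln k/k$. The transfer to finite graphs is standard \cite{alon,bhr}.

\medskip
\textbf{Theorem 3.} \textit{Fix $\eps>0$, let $\Delta$ and $d$ be sufficiently large, and let $r\ge1$ be arbitrary.}

\textit{(a) There is an unweighted $\Delta$-regular graph with $\Delta^{O(r)}$ vertices on which every network of depth $r$ has $\E|I|\le(1+\eps)(2\ln\Delta/\Delta)\,\alpha$.}

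\textit{(b) For every rational $a\in(0,1/2]$ there is a graph of average degree at most $d$, with $\alpha\ge an$, on which every network of depth $r$ has $\E|I|\le(1+\eps)(n/d)(1+2a\sqrt{\ln d})^2$.}

\medskip
\textit{Proof.} For $k\ge3$ there is a $k$-regular graph of girth greater than $2r+2$ with $k^{O(r)}$ vertices \cite{erdos}. Its bipartite double cover $B_k$ has the same properties, and independence ratio $1/2$. Run the layer maps of a given network on the $k$-regular tree. The outputs at the two ends of an edge have the same joint law there as in $B_k$. They therefore form a factor-of-i.i.d.\ independent set. Hence each vertex of $B_k$ is selected with probability at most $(1+o(1))\ln k/k$, uniformly in the network and in $r$. Taking $k=\Delta$ proves (a).

For (b), put $\lambda=\ln d$, $q=1+2a\sqrt\lambda$, $k=\lfloor d\sqrt\lambda/q\rfloor$ and $s=\lfloor d/q\rfloor$. Take disjoint copies of $B_k$ and of the clique $K_{s+1}$, so that the former contain a fraction $2a$ of the vertices. Then $\alpha\ge an$, and the average degree is at most $2ak+s\le d$. Since $d/3\le k\le d\sqrt\lambda$, we have $\ln k=(1+o(1))\lambda$. Each clique contributes at most one vertex, so
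\[
\frac{\E|I|}{n}\le(1+o(1))\,\frac{2a\ln k}{k}+\frac1{s+1}\le(1+o(1))\,\frac{2a\sqrt\lambda\,q+q}{d}=(1+o(1))\,\frac{q^2}{d}.
\]
\eop

With $a=1/(2\lceil\sqrt{\ln d}\rceil)$, part (b) gives $\E|I|\le4(1+\eps)n/d$. The best ratios attainable by networks whose depth does not grow with $n$ are therefore
\begin{equation}
\Big(\frac12+o(1)\Big)\frac{\Delta}{\ln\Delta}\quad\text{for maximum degree }\Delta,\qquad
\Big(\frac18+o(1)\Big)\frac{d}{\sqrt{\ln d}}\quad\text{for average degree }d.
\end{equation}
For bounded degree, regular bipartite graphs of large girth are asymptotically the hardest instances. Uneven degrees make the problem harder by a factor of order $\sqrt{\ln d}$, in line with the caution about regular benchmarks in Ref.~\cite{reply}.

\medskip
\textbf{Algorithmic development: relaxation.}
Like PI-GNN, our network first optimizes a continuous relaxation and then converts the result into an independent set. We begin with the first stage.

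The theta body $\THB(G')$ of a graph $G'$ \cite{gls} is the set of $y\in\mathbb R^{V(G')}$ for which there are vectors $\mathbf b_0$ and $\mathbf b_v$ with
\begin{equation}
|\mathbf b_0|=1,\qquad \langle\mathbf b_0,\mathbf b_v\rangle=|\mathbf b_v|^2=y_v,\qquad \langle\mathbf b_u,\mathbf b_v\rangle=0\ \text{ for all edges }uv .
\label{eq:theta}
\end{equation}
It is a compact convex subset of $[0,1]^{V(G')}$ and contains the indicator of every independent set. On an edge, $1-y_u-y_v=|\mathbf b_0-\mathbf b_u-\mathbf b_v|^2\ge0$.

Put $K_z=\THB(G[N[z]])$. We call $x\in[0,1]^V$ \emph{certified} if every vertex $z$ has a point $y^z\in K_z$ with $x_v\le y^z_v$ for all $v\in N[z]$. In particular, $x_u+x_v\le1$ on every edge. Let $\REL$ be the maximum of $\sum_vc_vx_v$ over certified $x$. Then $\REL\ge\OPT$.

\medskip
\textbf{Lemma 1.} \textit{Let $G$ have maximum degree at most $\Delta$, where $\Delta\geq 2$, and let $\rho\in(0,1)$. In $O(\rho^{-2}\ln\Delta)$ layers a network computes a certified $x$, with vectors (\ref{eq:theta}) for each $y^z$, such that $\sum_vc_vx_v\ge\REL-\rho\,c(V)$.}

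\medskip
\textit{Proof.} We apply the Frank--Wolfe method \cite{frank,jaggi} to a smoothed objective. Assume $c(V)>0$ and put $\eta=\rho/(3\ln(\Delta+1))$. For $y=(y^z)_z\in\prod_zK_z$ let
\[
F(y)=\sum_vc_v\phi_v(y),\qquad \phi_v(y)=-\eta\ln\sum_{z\in N[v]}e^{-y^z_v/\eta}.
\]
The function $\phi_v$ is concave and lies between $\min_{z}y_v^z-\rho/3$ and $\min_zy^z_v$, where $z$ ranges over $N[v]$. Its partial derivatives $\pi_{vz}\propto e^{-y_v^z/\eta}$ form a probability distribution on $N[v]$. Along a direction with entries in $[-1,1]$, its second derivative is $-1/\eta$ times a variance under this distribution, and hence is at least $-1/\eta$.

Start from $y=0$. In step $t=0,1,\dots$, each $z$ finds $s^z\in K_z$ that maximizes $\sum_{v\in N[z]}c_v\pi_{vz}s^z_v$ up to an error $(\rho/3)\sum_{v\in N[z]}c_v\pi_{vz}$. These errors add up to at most $\rho\,c(V)/3$. Then $z$ replaces $y^z$ by $(1-\gamma_t)y^z+\gamma_ts^z$, with $\gamma_t=2/(t+2)$, and averages the Gram matrices in the same way. One step takes two layers.

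Let $y^*$ certify an optimal $x$, so that $F(y^*)\ge\REL-\rho\,c(V)/3$. Let $h_t=[F(y^*)-F(y)]/c(V)-\rho/3$, evaluated after $t$ steps. Concavity and the bound on the second derivative give
\[
h_{t+1}\le(1-\gamma_t)h_t+\frac{\gamma_t^2}{2\eta}.
\]
By induction, $h_t\le2/(\eta(t+2))$ for $t\ge1$. After $\lceil6/(\eta\rho)\rceil$ steps we thus have $F(y)\ge\REL-\rho\,c(V)$. Finally set $x_v=\min_{z\in N[v]}y^z_v\ge\phi_v(y)$.
\eop

The certificates give each vertex $z$ a way to perturb its neighbors so that adjacent ones are negatively correlated. Write $y=y^z$. For $v\in N(z)$ with $x_v>0$ we have $y_v>0$ and $y_z<1$, and we define
\begin{equation}
\boldsymbol\xi^z_v=\frac{\sqrt{1-y_z}}{y_v}\,\mathbf b_v-\frac{\mathbf b_0-\mathbf b_z}{\sqrt{1-y_z}} .
\end{equation}
From $|\mathbf b_0-\mathbf b_z|^2=1-y_z$ and $\langle\mathbf b_0-\mathbf b_z,\mathbf b_v\rangle=y_v$ we obtain $\langle\boldsymbol\xi_u^z,\boldsymbol\xi_v^z\rangle=(1-y_z)\langle\mathbf b_u,\mathbf b_v\rangle/(y_uy_v)-1$. Consequently
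\begin{equation}
\langle\boldsymbol\xi_u^z,\boldsymbol\xi_v^z\rangle=-1\qquad\text{whenever $u,v,z$ form a triangle}.
\label{eq:minus}
\end{equation}
Taking $u=v$ and using $y\ge x$ gives
\begin{equation}
A_{vz}:=1+\frac12|\boldsymbol\xi^z_v|^2=\frac12+\frac{1-y_z}{2y_v}\le\frac{1+x_v-x_z}{2x_v}\le\min\Big\{\frac{e^{x_v-x_z}}{2x_v},\,\frac1{x_v}\Big\}.
\label{eq:cost}
\end{equation}
The factor $2x_v$ in Eq.~(\ref{eq:cost}) is the origin of the sharp constants.

\medskip
\textbf{Algorithmic development: rounding.}
The second stage selects vertices in parallel rounds. It raises the selection rates of the survivors so as to compensate for the vertices that were lost \cite{johansson,martinsson}. Triangles normally obstruct this approach, because adjacent vertices with common neighbors tend to survive together. We cancel that correlation exactly with Gaussian noise.

Let $x$ be certified and let $H$ be a set of vertices with $x_v>0$. A \emph{round with rates} $w\in[0,\infty)^V$ is the following experiment. Each vertex $z$ \emph{fires} with probability $1-e^{-w_z}$ and draws a standard Gaussian vector $\mathbf g^z$. All these choices are independent. For $v\in H$ put
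\[
S_v=\sum_{z\in N(v)}w_z,\qquad
\Gamma_v=\sum_{z\in N(v)}\sqrt{w_z}\,\langle\mathbf g^z,\boldsymbol\xi^z_v\rangle,\qquad
\sigma_v^2=\operatorname{Var}\Gamma_v,
\]
and define the \emph{cost} $D_v$ and the \emph{multiplier} $M_v$ by
\begin{equation}
D_v=S_v+\frac{\sigma_v^2}2=\sum_{z\in N(v)}A_{vz}w_z,\qquad
M_v=\one[\text{no neighbor of $v$ fires}]\;e^{S_v+\Gamma_v-\sigma_v^2/2}.
\end{equation}

\textbf{Lemma 2.} \textit{We have $\E M_v=1$, and $\E[M_uM_v]=1$ for adjacent $u,v\in H$. If the law of the round is reweighted by $M_v$, then $v$ still fires with probability $1-e^{-w_v}$, and $\ln M_v$ is Gaussian with mean $D_v$ and variance $\sigma_v^2\le2D_v$.}

\medskip
\textit{Proof.} No neighbor of $v$ fires with probability $e^{-S_v}$, and $\E e^{\Gamma_v}=e^{\sigma_v^2/2}$. This gives $\E M_v=1$. For an edge $uv$ let $C=w(N(u)\cap N(v))$. No vertex of $N(u)\cup N(v)$ fires with probability $e^{-S_u-S_v+C}$. By Eq.~(\ref{eq:minus}), $\operatorname{Cov}(\Gamma_u,\Gamma_v)=-C$. Hence $\E[M_uM_v]=e^Ce^{-C}=1$. The multiplier $M_v$ does not depend on whether $v$ fires. After reweighting, no neighbor of $v$ fires, and $\Gamma_v$ is Gaussian with mean and variance $\sigma_v^2$.
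\eop

We now iterate. The next lemma serves for both theorems. The weights $m_v$ and the initial rates $\beta_z$ are needed only for Theorem 2.

\medskip
\textbf{Lemma 3.} \textit{Let $0<\eps<1/20$, $d\ge d_0(\eps)$ and $\lambda=\ln d$. Let $x$ be certified, let $H\subseteq V$, and let $\beta\in[0,\infty)^V$ vanish on $H$. Suppose that every $v\in H$ has numbers $m_v\in[\eps,2]$ and $k_v\in[\eps d,\lambda d]$ such that}
\begin{equation}
x_v\ge\frac{\eps}{4\lambda},\qquad m(N(v)\cap H)\le k_vm_v,\qquad \beta(N(v))\le\eps\lambda x_v .
\label{eq:hyp}
\end{equation}
\textit{Given these data, $O(\eps^{-5}\lambda^3)$ layers produce a set $B$, containing each $z$ independently with probability $1-e^{-\beta_z}$, and an independent set $J\subseteq H$ with no neighbor in $B$, such that}
\begin{equation}
\Prob(v\in J)\ge(1-6\eps)\,\frac{2\lambda x_v}{k_v}\qquad\text{for all }v\in H.
\end{equation}

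\textit{Proof.} Put $L=(1-3\eps)\lambda$ and $T=\lceil24\lambda^3/\eps^5\rceil$. For $v\in H$ define
\[
W_v(0)=\frac{\eps^2}{24\lambda^2d}\,m_ve^{x_v},\qquad
\bar D_v=\frac{W_v(0)\,k_v}{2x_v},\qquad \delta_v=\eps\bar D_v .
\]
The assumed ranges, together with $e^x/x\ge2$, give
\begin{equation}
W_v(0)\le\frac1d,\qquad \frac{\eps^4}{24\lambda^2}\le\bar D_v\le\frac\eps2,\qquad T\delta_v>L .
\label{eq:ranges}
\end{equation}

\textit{The process.} We run rounds $t=0,1,\dots,T$ with rates $w(t)$, costs $D_v(t)$ and multipliers $M_v(t)$. Round $0$ has rates $\beta$, and $B$ is the set of vertices that fire in it. Each $v\in H$ keeps a weight and a clock,
\[
W_v(t+1)=W_v(t)M_v(t)\quad(t\ge0),\qquad
\Lambda_v(t)=\sum_{s=1}^{t-1}\big(D_v(s)+\delta_v\big)\quad(t\ge1).
\]
For $t\ge1$ we call $v$ \emph{active} if $\Lambda_v(t)<L$. Active vertices have rate $w_v(t)=W_v(t)$. All other vertices, including those outside $H$, have rate zero. By Eq.~(\ref{eq:ranges}), no vertex is active at time $T+1$. Each round takes $O(1)$ layers.

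Let $J$ consist of the $v\in H$ that fire in some round $t\ge1$ in which none of their neighbors fires. Such a vertex has $W_v(t)>0$, so none of its neighbors fired earlier. After round $t$ all its neighbors have rate zero. Thus no neighbor of $v$ ever fires. It follows that $J$ is independent and has no neighbor in $B$.

Fix $v\in H$, and omit the subscript $v$ from $W,M,D,S,\Lambda,\bar D$ and $\delta$. Let $\F_t$ be generated by the rounds before round $t$. Then $w(t)$, $W(t)$, $D(t)$ and $\Lambda(t+1)$ are $\F_t$-measurable. Let $\Q$ be the probability measure with density $\prod_{t=0}^TM(t)$. Its density on $\F_t$ is $W(t)/W(0)$. Under $\Q$ and given $\F_t$, round $t$ has the reweighted law of Lemma~2. The vertex $v$ is active in rounds $1,\dots,\tau$, for some $1\le\tau\le T$.

\textit{Step 1: the cost does not grow on average.} Let $u\in N(v)\cap H$. For $t\ge1$ we have $w_u(t+1)\le w_u(t)M_u(t)$, and Lemma~2 gives
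\[
\E_\Q[M_u(t)\mid\F_t]=\E[M_u(t)M(t)\mid\F_t]=1.
\]
Hence $\E_\Q[D(t+1)\mid\F_t]\le D(t)$ for $t\ge1$. The same identity for round $0$ gives $\E_\Q w_u(1)=W_u(0)$. By Eqs.~(\ref{eq:cost}) and (\ref{eq:hyp}),
\[
\E_\Q D(1)=\sum_{u\in N(v)\cap H}A_{vu}W_u(0)\le\frac{\eps^2}{24\lambda^2d}\,\frac{e^{x_v}}{2x_v}\,m(N(v)\cap H)\le\bar D .
\]
The same two equations give $D(0)\le\eps\lambda$.

\textit{Step 2: the vertex stays active for a long time.} For $1\le t\le T+1$ let
\[
R_t=\frac{(L-\Lambda(t))^+}{D(t)+\delta},
\]
so that $R_{T+1}=0$. The function $y\mapsto1/(y+\delta)$ is convex and decreasing on $[0,\infty)$. Jensen's inequality and Step 1 give
\[
\E_\Q[R_{t+1}\mid\F_t]\ge\frac{(L-\Lambda(t)-D(t)-\delta)^+}{D(t)+\delta}\ge R_t-\one[t\le\tau].
\]
Summing over $t$ and applying Jensen's inequality again, we find
\begin{equation}
\E_\Q\tau\ge\E_\Q R_1\ge\frac{L}{(1+\eps)\bar D}.
\label{eq:tau}
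\end{equation}

\textit{Step 3: the weight stays small.} Let $Z_t=\sum_{s=0}^{t-1}[\ln M(s)-D(s)]$. By Lemma~2,
\[
Y_t=\exp\Big(\frac\eps2Z_t-\frac{\eps^2}4\sum_{s=0}^{t-1}D(s)\Big)
\]
is a nonnegative $\Q$-supermartingale with $Y_0=1$. For $t\le\tau$ we have $\sum_{s=0}^{t-1}D(s)\le\eps\lambda+L=(1-2\eps)\lambda$. Since $W(0)\le1/d$, this gives $\ln W(t)\le-2\eps\lambda+Z_t$. Therefore $W(t)>d^{-\eps}$ with $t\le\tau$ forces $Z_t>\eps\lambda$, and hence $Y_t>d^{\eps^2/4}$. By the maximal inequality, this happens for some $t$ with $\Q$-probability at most $d^{-\eps^2/4}$.

Let $\mathcal B$ be the event that $W(t)>d^{-\eps}$ for some $t\le\tau$, or that $v$ fires in some round. By Lemma~2, the $\Q$-probability that $v$ fires in a round where its rate is at most $d^{-\eps}$ is at most $Td^{-\eps}$. Since $T$ is polylogarithmic in $d$, for large $d$ we have
\begin{equation}
\Q(\mathcal B)\le d^{-\eps^2/4}+Td^{-\eps}\le1/T .
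\label{eq:bad}
\end{equation}

\textit{Step 4: the selection probability.} Let $\mathcal E_t\in\F_t$ be the event that $t\le\tau$ and $v$ has not fired before round $t$. If $v$ fires for the first time in round $t$ and no neighbor fires in that round, then $v\in J$. These events are disjoint for different $t$. With $\psi(y)=(1-e^{-y})/y\ge1-y$ we obtain
\[
\Prob(v\in J)\ge\sum_{t=1}^T\E\big[\one_{\mathcal E_t}(1-e^{-W(t)})\,e^{-S(t)}\big]
=W(0)\;\E_\Q\sum_{t=1}^T\one_{\mathcal E_t}\,\psi(W(t))\,e^{-S(t)} .
\]
Outside $\mathcal B$, the last sum is at least
\[
(1-d^{-\eps})\sum_{t=1}^{\tau-1}\big(1-D(t)\big)\ge(1-d^{-\eps})(\tau-1-L),
\]
because $S(t)\le D(t)$ and $\Lambda(\tau)<L$. On $\mathcal B$ the sum is nonnegative. In all cases it is therefore at least $(1-d^{-\eps})(\tau-1-L-T\one_{\mathcal B})$. For large $d$ we have $d^{-\eps}\le\eps$ and $L+2\le2L\le\eps L/\bar D$. Equations (\ref{eq:tau}) and (\ref{eq:bad}) now yield
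\[
\Prob(v\in J)\ge(1-d^{-\eps})\,W(0)\Big(\frac{L}{(1+\eps)\bar D}-L-2\Big)
\ge(1-\eps)(1-2\eps)\,\frac{W(0)L}{\bar D}\ge(1-6\eps)\,\frac{2\lambda x_v}{k_v}.
\]
\eop

\textbf{Graphs of bounded degree.}
We prove Theorem 1 with $\REL$ in place of $\OPT$. Let $\eps<1/20$, $\lambda=\ln\Delta$ and $\theta=\eps/(4\lambda)$. Apply Lemma~1 with $\rho=\theta$. Then apply Lemma~3 with
\[
d=\Delta,\qquad H=\{v:x_v\ge\theta\},\qquad m\equiv1,\qquad k\equiv\Delta,\qquad\beta\equiv0.
\]
Independently of $J$, mark each vertex with probability $\eps/\Delta$. Let $I$ consist of the vertices that are marked or lie in $J$, and that have no marked neighbor. Two adjacent vertices of $I$ would both be unmarked and hence both in $J$, so $I$ is independent. Moreover,
\[
\Prob(v\in I)\ge(1-\eps)\Big[\frac\eps\Delta+(1-\eps)\Prob(v\in J)\Big]\ge(1-8\eps)\,\frac{2\lambda}{\Delta}\,(x_v+\theta).
\]
For $x_v\ge\theta$ the last inequality follows from Lemma~3, and for $x_v<\theta$ the term $\eps/\Delta=4\lambda\theta/\Delta$ suffices. Since $\sum_vc_v(x_v+\theta)\ge\REL$, we obtain $\E\,c(I)\ge(1-8\eps)(2\lambda/\Delta)\REL$. Rescaling $\eps$ completes the proof.
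\eop

The same network also matches greedy algorithms, to leading order, on the benchmark of Ref.~\cite{angelini}. Set $x_v=1/2$ if $v$ lies in no triangle, and $x_v=0$ otherwise. On each closed neighborhood this is an average of two indicators of independent sets, so it is certified. A random $\Delta$-regular graph has $o(n)$ triangles with high probability as $n\to\infty$. Thus $\REL\ge(1/2-o(1))n$, and $\E|I|\ge(1-\eps-o(1))\,n\ln\Delta/\Delta$.

\medskip
\textbf{Graphs with hubs.}
We turn to Theorem 2. Here two contributions must be collected in one independent set. Vertices with small $x_v$ are selected by the random-priority rule of Ref.~\cite{bhr}, and the others by Lemma~3.

Let $\eps<1/20$ and $\lambda=\ln d$. First delete all vertices of degree greater than $\eps\lambda d/3$. There are at most $3n/(\eps\lambda)$ of them. From now on, neighborhoods and degrees refer to the remaining graph, with vertex set $V'$. Apply Lemma~1 to it with $\rho=1/\lambda$, and define
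\[
\ell_z=\deg z+\eps d,\qquad b_z=\frac{\ln(1/\eps)}{\ell_z},\qquad
H=\Big\{v\in V':\ x_v\ge\frac1{\eps^3\lambda},\ \ b(N(v))\le\eps\lambda x_v\Big\},\qquad U=V'\setminus H.
\]
We have $\sum_vb(N(v))=\sum_zb_z\deg z\le n\ln(1/\eps)$. Every vertex of $U$ violates one of the two conditions, so $x(U)\le n/(\eps^3\lambda)+n\ln(1/\eps)/(\eps\lambda)$. Together with the losses from the deletion and from Lemma~1, this gives
\begin{equation}
x(H)\ge\alpha-C_\eps\,n/\lambda,
\label{eq:xH}
\end{equation}
where $C_\eps$ depends only on $\eps$.

Set $\beta=b$ on $U$ and $\beta=0$ on $H$. For $v\in H$ set
\[
m_v=x_v+\eps,\qquad k_v=\eps d+\frac{m(N(v)\cap H)}{m_v}\le\eps d+\frac23\lambda d\le\lambda d .
\]
All hypotheses of Lemma~3 hold. To realize round $0$, let each $z\in U$ draw an exponential variable $E_z$ of mean one and fire if $E_z\le\beta_z$. Let $J_0$ consist of those $z\in B$ for which $E_z<E_u$ for all neighbors $u\in U$. Then $I=J_0\cup J$ is independent. Since $\deg z+1\le\ell_z$ for large $d$,
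\[
\Prob(z\in J_0)\ge\int_0^{b_z}e^{-s\ell_z}\,ds=\frac{1-\eps}{\ell_z}\qquad(z\in U).
\]
For $v\in H$ put $p_v=2\sqrt{\lambda x_vm_v}$, so that $2\lambda x_v/k_v=p_v^2/(2m_vk_v)$. Lemma~3 and the Cauchy--Schwarz inequality give
\begin{equation}
\frac{\E|I|}{1-6\eps}\ge\sum_{z\in U}\frac1{\ell_z}+\sum_{v\in H}\frac{p_v^2}{2m_vk_v}
\ge\frac{\big(|U|+p(H)\big)^2}{\ell(U)+2\sum_{v\in H}m_vk_v}.
\label{eq:cs}
\end{equation}
On every edge inside $H$ we have $m_u+m_v\le1+2\eps$. Therefore
\[
2\sum_{v\in H}m_vk_v=2\eps d\,m(H)+2\sum_{uv\in E(G[H])}(m_u+m_v)\le4\eps d\,|H|+(1+2\eps)\sum_{v\in H}\deg v,
\]
and the denominator in Eq.~(\ref{eq:cs}) is at most $(1+6\eps)nd$. For the numerator, note that $p_v\ge2\sqrt\lambda\,x_v$ and $p_v\ge2/\eps$ on $H$. For large $d$, Eq.~(\ref{eq:xH}) then gives
\[
|U|+p(H)=|V'|+\sum_{v\in H}(p_v-1)\ge(1-\eps)\big(n+2\sqrt\lambda\,x(H)\big)\ge(1-\eps)^2\big(n+2\sqrt\lambda\,\alpha\big).
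\]
Thus $\E|I|\ge(1-16\eps)(n+2\sqrt\lambda\,\alpha)^2/(nd)$. Rescaling $\eps$ proves Theorem~2.
\eop

\textbf{Runtimes.}
Although our model permits arbitrary layer maps, the construction needs only efficient ones. In the first stage, each vertex solves semidefinite programs over its own neighborhood to inverse polylogarithmic accuracy, which takes polynomial time \cite{gls}. The second stage uses a factorization of the local Gram matrix, Gaussian sampling, sums and exponentials. In real arithmetic and for fixed $\eps$, the total work is $n\,\mathrm{poly}(\Delta)$ in Theorem~1 and $n\,\mathrm{poly}(d)$ in Theorem~2. The number of layers does not depend on $n$, and the output never violates a constraint.

Locality also yields a constant-time estimator. Sample a vertex uniformly, and simulate the network of Theorem~1 on its neighborhood of radius equal to the depth, with fresh random features. The result is a Bernoulli variable with mean $\E|I|/n$. Since $\alpha\ge n/(\Delta+1)$, this mean is bounded below in terms of $\Delta$ alone. A number of queries depending only on $\Delta$ and $\eps$ therefore estimates $\E|I|$ to relative error $\eps$, with probability at least $2/3$. This estimates $\alpha$ within a factor $(1/2+o(1))\Delta/\ln\Delta$. Combined with the lower bound of Ref.~\cite{alon}, it shows that the best constant-time ratio is $\Theta(\Delta/\log\Delta)$.

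\medskip
\textbf{Prospects and limitations.}
Our results show that parallel message passing can improve on the worst-case ratio of the greedy algorithm by an unbounded factor. That factor has order $\ln\Delta$ for bounded degree, and at least order $\sqrt{\ln d}$ in the presence of hubs. The statements are asymptotic, and the thresholds $\Delta_0$ and $d_0$ produced by the proofs are very large. They say nothing about the degrees $3$ and $5$ studied in Ref.~\cite{reply}. Our layers are designed rather than learned, and we do not claim that gradient training finds them. Conversely, Theorem~3 does not cover rewiring, or training on the instance with gradients pooled over the whole graph. Global information can help: for fixed $\Delta$, a centralized polynomial-time algorithm attains the ratio $\Delta/\log^2\Delta$ up to powers of $\log\log\Delta$ \cite{bgg}.

\medskip
\textbf{Conceptual novelty.}
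Several of our ingredients are known. Reweighting the survivors so that their weights form martingales goes back to Johansson \cite{johansson}. The firing probability $1-e^{-w}$, the compensation $e^{w}$, and the analysis by a change of measure were used by Martinsson \cite{martinsson} in a sequential process on triangle-free graphs. Step 2 is a martingale form of Shearer's convexity argument \cite{shearer}, and the weighted degrees $m(N(v))/m_v$ appear in the local Shearer bound of Martinsson and Steiner \cite{ms}. Projecting a vector solution onto a neighborhood follows Karger, Motwani and Sudan \cite{kms}.

Triangles have been treated before by boosting a random color class of a neighborhood, in Johansson's method (see Ref.~\cite{bgg}) and more recently by Dhawan \cite{dhawan}. They have also been controlled through potential functions \cite{davies}, in the recent proof of the Ajtai--Erd\H os--Koml\'os--Szemer\'edi conjecture \cite{openai} and in its extension to local demands \cite{ddmns}. Those works concern graphs with restricted neighborhoods, and the bounds of Refs.~\cite{dhawan,openai,ddmns} lose constant factors.

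What we add is the Gaussian multiplier of Lemma~2. It removes the effect of triangles exactly, at the cost given in Eq.~(\ref{eq:cost}), and it needs only a certificate that each vertex can compute from its own neighborhood. This cost agrees with the Rahman--Vir\'ag bound at $x_v=1/2$ and scales as $1/x_v$ below it. As a result, one rounding procedure attains the optimal leading constant on all graphs, for both the maximum and the average degree.

\begin{thebibliography}{99}

\bibitem{angelini} M.~C. Angelini and F. Ricci-Tersenghi, \emph{Modern graph neural networks do worse than classical greedy algorithms in solving combinatorial optimization problems like maximum independent set}, arXiv:2206.13211.

\bibitem{schuetz} M.~J.~A. Schuetz, J.~K. Brubaker, and H.~G. Katzgraber, \emph{Combinatorial optimization with physics-inspired graph neural networks}, Nat. Mach. Intell. \textbf{4}, 367 (2022).

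\bibitem{reply} M.~J.~A. Schuetz, J.~K. Brubaker, and H.~G. Katzgraber, Reply to Ref.~\cite{angelini}, arXiv:2302.03602.

\bibitem{rahman} M. Rahman and B. Vir\'ag, \emph{Local algorithms for independent sets are half-optimal}, Ann. Probab. \textbf{45}, 1543 (2017).

\bibitem{gamarnik} D. Gamarnik, \emph{Barriers for the performance of graph neural networks (GNN) in discrete random structures}, Proc. Natl. Acad. Sci. USA \textbf{120} (2023).

\bibitem{sato19} R. Sato, M. Yamada, and H. Kashima, \emph{Approximation ratios of graph neural networks for combinatorial problems}, arXiv:1905.10261.

\bibitem{sato21} R. Sato, M. Yamada, and H. Kashima, \emph{Random features strengthen graph neural networks}, in Proc. SIAM International Conference on Data Mining (2021).

\bibitem{greed} M.~M. Halld\'orsson and J. Radhakrishnan, \emph{Greed is good: Approximating independent sets in sparse and bounded-degree graphs}, Algorithmica \textbf{18}, 145 (1997).

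\bibitem{bhr} R.~B. Boppana, M.~M. Halld\'orsson, and D. Rawitz, \emph{Simple and local independent set approximation}, arXiv:1803.00786.

\bibitem{alon} N. Alon, \emph{On constant time approximation of parameters of bounded degree graphs}, in \emph{Property Testing} (Springer, 2010).

\bibitem{erdos} P. Erd\H os and H. Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12}, 251 (1963).

\bibitem{gls} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver, \emph{Geometric Algorithms and Combinatorial Optimization} (Springer, 1988).

\bibitem{frank} M. Frank and P. Wolfe, \emph{An algorithm for quadratic programming}, Naval Res. Logist. Quart. \textbf{3}, 95 (1956).

\bibitem{jaggi} M. Jaggi, \emph{Revisiting Frank--Wolfe: Projection-free sparse convex optimization}, in Proc. International Conference on Machine Learning (2013).

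\bibitem{johansson} A. Johansson, \emph{Asymptotic choice number for triangle free graphs}, DIMACS technical report (1996).

\bibitem{martinsson} A. Martinsson, \emph{Triangle-free $d$-degenerate graphs have small fractional chromatic number}, arXiv:2501.18238.

\bibitem{bgg} N. Bansal, A. Gupta, and G. Guruganesh, \emph{On the Lov\'asz theta function for independent sets in sparse graphs}, in Proc. ACM Symposium on Theory of Computing (2015).

\bibitem{shearer} J.~B. Shearer, \emph{A note on the independence number of triangle-free graphs}, Discrete Math. \textbf{46}, 83 (1983).

\bibitem{ms} A. Martinsson and R. Steiner, \emph{Local Shearer bound}, arXiv:2501.00567.

\bibitem{kms} D. Karger, R. Motwani, and M. Sudan, \emph{Approximate graph coloring by semidefinite programming}, J. ACM \textbf{45}, 246 (1998).

\bibitem{dhawan} A. Dhawan, \emph{Fractional coloring via entropy}, arXiv:2603.17730.

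\bibitem{davies} E. Davies, \emph{Random independent sets and local sparsity}, arXiv:2609.04654.

\bibitem{openai} OpenAI, \emph{A logarithmic independence bound for clique-free graphs}, preprint, github.com/openai/math (2026).

\bibitem{ddmns} E. Davies, A. Dhawan, A. Methuku, H. Nguyen, and J. Seo, \emph{Fractional colorings of $K_r$-free graphs with local demands}, arXiv:2611.04297.

\end{thebibliography}

\end{document}
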